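\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\mathsf d}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\lip}{lip}

\title{\bf Riesz meets Bishop--Gromov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Riesz's rearrangement inequality, for every non-increasing kernel of the distance, on Riemannian manifolds with non-negative Ricci curvature and Euclidean volume growth, and more generally on non-collapsed ${\rm RCD}(0,N)$ spaces with Euclidean volume growth. On every such manifold the optimal constant is the asymptotic volume ratio. We also prove a companion lower bound, which extends the volume growth estimate from points to arbitrary sets. Together they give non-local P\'olya--Szeg\H{o} inequalities whose limiting equality case is the Maz'ya--Shaposhnikova formula. Symmetries of the space are replaced by a minimum principle for the distribution function of ball averages.
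\end{abstract}

\section{Introduction}

Let $N\ge2$, $p\ge 1$, and let $\rho:(0,\infty)\to[0,\infty)$ be non-increasing. The non-local energy of a function $v$ on $\R^N$ is
\[
\E_\rho(v):=\int_{\R^N}\int_{\R^N}|v(x)-v(y)|^p\rho(|x-y|)\,dx\,dy .
\]
The choice $\rho(t)=t^{-N-sp}$ gives the $p$-th power of the Gagliardo seminorm. Its behaviour as $s\uparrow1$ was found by Bourgain--Brezis--Mironescu \cite{BBM}, and as $s\downarrow0$ by Maz'ya--Shaposhnikova \cite{MS}. Between these endpoints, sharp estimates for $\E_\rho$ rest on Riesz's inequality for symmetric decreasing rearrangements \cite{Riesz,LL}:
\begin{equation}\label{R}\tag{R}
\iint f(x)g(y)\rho(|x-y|)\,dx\,dy\le\iint f^*(x)g^*(y)\rho(|x-y|)\,dx\,dy .
\end{equation}
It yields the non-local P\'olya--Szeg\H{o} principle \cite{AL} and the sharp fractional isoperimetric inequality \cite{FS}.

Han--Pinamonti--Xu--Zambanini \cite{HPXZ} carried the Maz'ya--Shaposhnikova formula to metric measure spaces $(X,\dd,\mm)$. For non-collapsed spaces of non-negative Ricci curvature their result reads
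\begin{equation}\label{MS}\tag{MS}
\lim_{s\downarrow0}s\int_X\int_X\frac{|v(x)-v(y)|^p}{\dd(x,y)^{N+sp}}\,d\mm\,d\mm=\frac{2N\omega_N}{p}\,\theta\,\|v\|_{L^p}^p ,
\end{equation}
for $v\in L^p$ with finite energy for some $s$. Here $\omega_N$ is the volume of the Euclidean unit ball and
\[
\theta:=\lim_{r\to\infty}\frac{\mm(B_r(x))}{\omega_Nr^N}
\]
is the asymptotic volume ratio. See \cite{DFP,GYZ,Pin} for later work on this limit. The same number governs the local theory: it gives the sharp isoperimetric inequality of Brendle \cite{Br} and Balogh--Krist\'aly \cite{BK}, and the P\'olya--Szeg\H{o} inequality for gradients \cite{BK}. This suggests that $\theta$ should control the non-local energies themselves, and not only their limits.

The obstacle is \eqref{R}. Its classical proofs use Steiner symmetrization or reflections, and so do its extensions to spheres and hyperbolic spaces by Baernstein--Taylor \cite{BT} and Burchard--Schmuckenschl\"ager \cite{BS}. A manifold with a Ricci lower bound has in general no symmetry. The closest available substitute is the heat flow. If $\rho$ is a mixture of Gaussians, one can bound $\rho(\dd)$ from above by heat kernels, following Cheeger--Yau \cite{CY}, and then symmetrize the heat equation in the manner of Talenti \cite{Ta} and B\'erard--Gallot \cite{BG}. This says nothing about other kernels, such as the indicator of a ball, and it gives no lower bounds.

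In this paper we prove that, for every non-increasing $\rho$ vanishing at infinity,
\begin{equation}\label{GR}\tag{GR}
\int_X\int_X f(x)g(y)\rho(\dd(x,y))\,d\mm\,d\mm\le\theta\iint f^*(x)g^*(y)\rho(|x-y|)\,dx\,dy,
\end{equation}
where the rearrangements are taken with respect to $\theta\,dx$. On a manifold, \eqref{GR} contains the sharp isoperimetric inequality as a short-range limit. We also prove a lower bound for the interaction of a set with the complement of another. To our knowledge both results are new for smooth manifolds.

The idea is to study the volume of a set seen in a moving ball, together with its truncated integral:
\[
u(y,r)=\mm(A\cap B_r(y)),\qquad F(\lambda,r)=\int_X\min\{u(y,r),\lambda\}\,d\mm(y).
\]
In $\R^N$ the function $u$ solves Darboux's wave equation. Under the curvature bound it solves the corresponding inequality, which by itself has no maximum principle. However, Bishop's inequality forces $(\partial_ru,\nabla u)$ to be quantitatively time-like. This turns the hyperbolic inequality for $u$ into an \emph{elliptic} inequality for $F$ in the two variables $(\lambda,r)$. Its crudest consequence is the concavity of $F$ in $r^N$, a relative of Kneser's lemma on parallel volumes \cite{Kn}. Isoperimetry then supplies a Neumann condition along curves defined by pencils of spheres. In $\R^N$ the method gives a proof of \eqref{R} that uses no symmetrization.

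\section{Main results}

\subsection{General theory}

We write $V(r):=\omega_Nr^N$, and $|E|$ for Lebesgue measure.

\begin{assumption}\label{ass}
$(X,\dd,\mm)$ is a non-collapsed ${\rm RCD}(0,N)$ space in the sense of \cite{DPG}, that is, $\mm=\mathcal H^N$. Moreover $N\ge2$ and $\theta>0$. The kernel $\rho:(0,\infty)\to[0,\infty)$ is non-increasing and tends to $0$ at infinity.
\end{assumption}

Every complete $N$-manifold with ${\rm Ric}\ge0$ and Euclidean volume growth is such a space. For a Borel set $E\subset X$ of finite measure, let $E^*$ and $E^\circ$ be the open balls of $\R^N$ centred at the origin with
\[
\theta|E^*|=\mm(E),\qquad |E^\circ|=\mm(E).
\]
If the sets $\{|f|>t\}$, $t>0$, have finite measure, we say that $f$ vanishes at infinity. We then put $f^*:=\int_0^\infty\one_{\{|f|>t\}^*}\,dt$ and define $f^\circ$ likewise.

\begin{theorem}[Generalized Riesz inequality]\label{th:A}
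Under Assumption \ref{ass}, inequality \eqref{GR} holds for all Borel functions $f,g\ge0$ vanishing at infinity.
\end{theorem}

\begin{theorem}[Volume growth for sets]\label{th:B}
Under Assumption \ref{ass}, for all Borel sets $A,B\subset X$ of finite measure,
\begin{equation}\label{GB}
\int_A\int_{X\setminus B}\rho(\dd(x,y))\,d\mm(y)\,d\mm(x)\ge\theta\int_{A^\circ}\int_{\R^N\setminus B^*}\rho(|x-y|)\,dy\,dx .
\end{equation}
\end{theorem}

For $B=\emptyset$, $\rho=\one_{(0,r)}$ and $A$ shrinking to a point, \eqref{GB} becomes $\mm(B_r(x))\ge\theta V(r)$.

\subsubsection*{Tools from comparison geometry}

We use the following known facts. For manifolds, all but the last are classical.
\begin{itemize}
\item[A)] $X$ is proper and geodesic. The ratio $\mm(B_r(y))/V(r)$ is non-increasing in $r$ and takes values in $[\theta,1]$ \cite{St,DPG}. Hence $\mm(B_R(y)\setminus B_r(y))\le V(R)-V(r)$ for $r<R$, and spheres are negligible.
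\item[B)] For $y\in X$ and $t\in(0,1)$ there is an a.e.\ defined Borel map $T_t$ such that $T_t(x)$ lies on a geodesic from $y$ to $x$, at distance $t\,\dd(x,y)$ from $y$, and $(T_t)_\#\mm\le t^{-N}\mm$ \cite{St,GRS}.
\item[C)] Almost every $y$ is regular: $(X,\dd/\delta,\mm/\delta^N,y)$ converges to $(\R^N,|\cdot|,dx,0)$ in the pointed measured Gromov--Hausdorff sense as $\delta\downarrow0$ \cite{DPG}.
\item[D)] For a Lipschitz function $v$, the minimal weak upper gradient $|\nabla v|$ is bounded a.e.\ by the descending slope $\limsup_{y'\to y}(v(y)-v(y'))_+/\dd(y,y')$ \cite{AGS1}. A continuous Sobolev function with $|\nabla v|\le L$ a.e.\ is $L$-Lipschitz \cite{AGS2}.
\item[E)] For $\dd_x:=\dd(x,\cdot)$ one has $|\nabla\dd_x|=1$ a.e., and $-\int\nabla\chi\cdot\nabla(\dd_x^2/2)\,d\mm\le N\int\chi\,d\mm$ for every compactly supported Lipschitz $\chi\ge0$ \cite{Gi}.
\item[F)] A bounded Borel set $E$ has lower outer Minkowski content at least $N(\theta\omega_N)^{1/N}\mm(E)^{1-1/N}$, and the constant is sharp \cite{BK}. By integration, if $\mm(E)>0$, the closed $s$-neighbourhood $E^s$ satisfies
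\[
\mm(E^s)^{1/N}\ge\mm(E)^{1/N}+(\theta\omega_N)^{1/N}s .
\]
\end{itemize}

Outside a countable set, $\rho(t)=\nu((t,\infty))$ for a non-negative measure $\nu$ on $(0,\infty)$. By the layer-cake formula and monotone convergence, it suffices to prove both theorems for $\rho=\one_{(0,r)}$ and for indicators of sets $A,B$ of finite measure, with $A$ bounded and $\mm(A)>0$. We fix such an $A$ and set
\[
u(y,r):=\mm(A\cap B_r(y)),\qquad F(\lambda,r):=\int_X\min\{u(y,r),\lambda\}\,d\mm(y)
\]
for $\lambda\ge0$ and $r>0$. By A), both functions are continuous and $u\le\min\{\mm(A),V(r)\}$. The function $F$ is concave in $\lambda$, and for $\lambda>0$
\begin{equation}\label{Fder}
\partial_\lambda^-F=\mm\{u(\cdot,r)\ge\lambda\},\qquad\partial_\lambda^+F=\mm\{u(\cdot,r)>\lambda\}.
\end{equation}

\subsubsection*{The Euclidean model}

Fix $a>0$; its value will be chosen in each proof. For $y\in\R^N$ with $|y|=\tau$, put
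\[
U(\tau,r):=|B_a(0)\cap B_r(y)|,\qquad F^\circ(\lambda,r):=\int_{\R^N}\min\{U(|y|,r),\lambda\}\,dy .
\]
We also set
\[
h(\tau,r):=\frac{\tau^2+r^2-a^2}{2\tau r},\qquad W(h):=\int_{S^{N-1}}(\xi_1-h)_+\,d\xi\quad(h\in\R).
\]
The part of $\partial B_r(y)$ inside $B_a(0)$ is a cap $\{\xi_1>h(\tau,r)\}$. Therefore $U\in C^1((0,\infty)^2)$, with
\[
\sigma:=\partial_rU=r^{N-1}\int_{\{\xi_1>h\}}d\xi,\qquad\gamma:=-\partial_\tau U=r^{N-1}\int_{\{\xi_1>h\}}\xi_1\,d\xi\ge0 .
\]
In particular
\begin{equation}\label{cap}
\gamma=h\sigma+r^{N-1}W(h).
\end{equation}
On the region
\[
\Omega:=\big\{(\lambda,r):\ r>0,\ 0<\lambda<\min\{V(a),V(r)\}\big\}
\]
the equation $U(\tau,r)=\lambda$ defines a smooth function $\tau=\tau(\lambda,r)\in(|a-r|,a+r)$. There $|h|<1$ and $\gamma>0$.

\begin{lemma}\label{lem:model}
$F^\circ$ is smooth in $\Omega$, where $F^\circ_\lambda=V(\tau)$ and
\[
F^\circ_{\lambda\lambda}=-\frac{V'(\tau)}{\gamma},\qquad F^\circ_{\lambda r}=\frac{V'(\tau)\sigma}{\gamma},\qquad F^\circ_{rr}-\frac{N-1}rF^\circ_r=\frac{V'(\tau)}{\gamma}(\gamma^2-\sigma^2).
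\]
\end{lemma}

\begin{proof}
Let $I(\tau,r)$ be the measure of $\{(x,y):|x|<a,\ |y|<\tau,\ |x-y|<r\}$. The substitution $y\mapsto x-y$ shows that $I$ is symmetric. Hence $\partial_\tau I=V'(\tau)U(\tau,r)$ and $\partial_rI=V'(r)U(r,\tau)$. Since $F^\circ=V(a)V(r)-I(\tau,r)+\lambda V(\tau)$, we obtain
\[
F^\circ_\lambda=V(\tau),\qquad F^\circ_r=V'(r)\big(V(a)-U(r,\tau)\big).
\]
These are smooth in $\Omega$. The formulas for $F^\circ_{\lambda\lambda}$ and $F^\circ_{\lambda r}$ follow from $\tau_\lambda=-1/\gamma$ and $\tau_r=\sigma/\gamma$.

Both $V'(\tau)\sigma(\tau,r)$ and $V'(\tau)\gamma(\tau,r)$ are symmetric in $(\tau,r)$. The first equals $\partial_\tau\partial_rI$. The second is a constant times $(\tau r\sqrt{1-h^2})^{N-1}$, and $\tau r\sqrt{1-h^2}$ is twice the area of the triangle with sides $a,\tau,r$. Thus
\[
V'(r)\,\partial_r\Big(\frac{F^\circ_r}{V'(r)}\Big)=V'(r)\big(\gamma(r,\tau)-\sigma(r,\tau)\tau_r\big)=V'(\tau)\Big(\gamma-\frac{\sigma^2}\gamma\Big),
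\]
which is the last formula.
\end{proof}

\subsubsection*{Differential inequalities for ball averages}

For $\eps>0$ choose a smooth $\eta\ge0$ with compact support in $(0,\eps)$ and integral one. Let $K(s):=\int_s^\infty\eta$ and
\[
u_\eps(y,r):=\int u(y,r+s)\eta(s)\,ds=\int_AK(\dd(x,y)-r)\,d\mm(x).
\]
This function is smooth in $r$. Locally uniformly in $r$, it and its $r$-derivatives are Lipschitz and compactly supported in $y$. Also $u_\eps\to u$ locally uniformly. We write $\lip$ for the pointwise Lipschitz constant in $y$.

\begin{lemma}\label{lem:grad}
For all $y\in X$, $r>0$ and $h\in\R$,
\[
\lip u_\eps(y,r)\le h\,\partial_ru_\eps(y,r)+(r+\eps)^{N-1}W(h).
\]
\end{lemma}

\begin{proof}
The right-hand side is continuous in $y$. It is non-negative, since $0\le\partial_ru_\eps\le V'(r+\eps)$ and $W(h)\ge N\omega_N\max\{-h,0\}$.

Let $y$ be regular, let $y_j\to y$ with $\delta_j:=\dd(y,y_j)>0$, and put
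\[
b_j(x):=\frac{\dd(x,y_j)-\dd(x,y)}{\delta_j}\in[-1,1].
\]
By Taylor's formula,
\begin{align*}
\frac{u_\eps(y,r)-u_\eps(y_j,r)}{\delta_j}&=\int_A\eta(\dd_y-r)\,b_j\,d\mm+O(\delta_j)\\
&\le h\,\partial_ru_\eps(y,r)+\int_X\eta(\dd_y-r)(b_j-h)_+\,d\mm+O(\delta_j).
\end{align*}
If $z$ lies on a geodesic from $y$ to $x$, the triangle inequality gives $b_j(x)\le b_j(z)$. Fix $L>0$ and apply B) with $t=L\delta_j$. The last integral is at most
\[
(L\delta_j)^{-N}\int_X\eta\Big(\frac{\dd(z,y)}{L\delta_j}-r\Big)(b_j(z)-h)_+\,d\mm(z).
\]
In the rescaled spaces of C), the points $y_j$ subconverge to a unit vector $e$. So this expression converges to
\[
\int_{\R^N}\eta(|x|-r)\big(|Lx-e|-|Lx|-h\big)_+\,dx,
\]
which does not depend on $e$. As $L\to\infty$, it tends to
\[
W(h)\int\eta(s-r)s^{N-1}\,ds\le(r+\eps)^{N-1}W(h).
\]
By D), the asserted bound holds a.e.\ for $|\nabla v|$, where $v:=u_\eps(\cdot,r)$.

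Now let $y$ be arbitrary and let $L$ exceed the right-hand side at $y$. Then $|\nabla v|\le L$ a.e.\ on some ball $B_\delta(y)$. By D), the function $\min\{|v-v(y)|,\,L(\delta-\dd_y)_+\}$ is $L$-Lipschitz. It equals $|v-v(y)|$ near $y$, so $\lip v(y)\le L$.
\end{proof}

\begin{lemma}[Darboux inequality]\label{lem:darboux}
For every compactly supported Lipschitz $\chi\ge0$,
\[
\int_X\chi\Big(\partial_r^2u_\eps-\frac{N-1}r\partial_ru_\eps\Big)d\mm\le-\int_X\nabla\chi\cdot\nabla u_\eps\,d\mm .
\]
\end{lemma}

\begin{proof}
Fix $x$ and apply E) to the non-negative test function $-\chi K'(\dd_x-r)/\dd_x$. With $K',K''$ evaluated at $\dd_x-r$, we get
\[
-\int\nabla\chi\cdot\nabla K(\dd_x-r)\,d\mm\ge\int\chi\Big(K''+\frac{N-1}{\dd_x}K'\Big)d\mm\ge\int\chi\Big(K''+\frac{N-1}{r}K'\Big)d\mm .
\]
The second inequality holds because $K'\le0$, and $K'=0$ unless $\dd_x>r$. Now integrate over $x\in A$. This is legitimate because $x\mapsto K(\dd_x-r)$ is bounded and weakly continuous from $A$ into the Hilbert space $W^{1,2}(X)$.
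\end{proof}

The next lemma is the heart of the paper.

\begin{lemma}[Minimum principle]\label{lem:min}
\begin{itemize}
\item[(i)] For each $\lambda$, $F(\lambda,r)$ is a concave function of $V(r)$.
\item[(ii)] For $\beta>0$, $c\in\R$ and $\kappa>0$, the function $F-\beta F^\circ+cV(r)+\kappa r$ has no local minimum in $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Put
\[
G(\lambda,s):=\int\min\{s,\lambda+t\}\eta(t)\,dt,\qquad F_\eps(\lambda,r):=\int_XG(\lambda,u_\eps(y,r))\,d\mm(y).
\]
Then $F_\eps$ is smooth for $\lambda,r>0$, and $F_\eps\to F$ locally uniformly. We have $G_s\ge0$ and $G_{ss}=G_{\lambda\lambda}=-G_{\lambda s}=-\eta(s-\lambda)$. Write $\zeta:=\eta(u_\eps-\lambda)$ and $\dot u:=\partial_ru_\eps$, so that
\[
(F_\eps)_{\lambda\lambda}=-\int\zeta\,d\mm,\qquad(F_\eps)_{\lambda r}=\int\zeta\dot u\,d\mm .
\]
Apply Lemma \ref{lem:darboux} to $G_s(\lambda,u_\eps)$, multiplied by a cut-off equal to one near the support of $u_\eps(\cdot,r)$. This gives
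\begin{equation}\label{hyp}
(F_\eps)_{rr}-\frac{N-1}r(F_\eps)_r\le-\int\zeta\,\big(\dot u^2-|\nabla u_\eps|^2\big)\,d\mm .
\end{equation}
Lemma \ref{lem:grad} with $h=1$ gives $|\nabla u_\eps|\le\dot u$. So the right-hand side is non-positive, and (i) follows.

For (ii), suppose that $(\lambda_0,r_0)\in\Omega$ is a local minimum. Let $\tau,h,\sigma,\gamma$ be the model quantities at this point; they are constants from now on. Define
\[
w:=(r+\eps)^{N-1}W(h),\qquad P:=(1-h^2)\sigma-hw,\qquad Q:=(1-h^2)\sigma^2+w^2 .
\]
By Lemma \ref{lem:grad},
\[
\dot u^2-|\nabla u_\eps|^2\ge\dot u^2-(h\dot u+w)^2=(1-h^2)(\dot u-\sigma)^2+2P\dot u-Q\ge2P\dot u-Q .
\]
Inserting this in \eqref{hyp}, we find
\begin{equation}\label{ell}
\mathcal L_\eps F_\eps\le0,\qquad\mathcal L_\eps:=\partial_r^2+2P\,\partial_\lambda\partial_r+Q\,\partial_\lambda^2-\frac{N-1}r\partial_r .
\end{equation}
The principal part of $\mathcal L_\eps$ is non-negative, since $Q-P^2=(1-h^2)(h\sigma+w)^2$.

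Let $\psi:=\beta F^\circ-cV-\kappa r-|(\lambda,r)-(\lambda_0,r_0)|^4$. Then $F-\psi$ has a strict local minimum at $(\lambda_0,r_0)$. So $F_\eps-\psi$ has local minima converging to this point, and at them $\mathcal L_\eps\psi\le\mathcal L_\eps F_\eps\le0$. In the limit,
\[
\mathcal L_0\psi(\lambda_0,r_0)\le0 .
\]
For $\eps=0$ and $r=r_0$, formula \eqref{cap} says that $h\sigma+w=\gamma$. Hence $2P\sigma-Q=\sigma^2-\gamma^2$, and Lemma \ref{lem:model} gives $\mathcal L_0F^\circ(\lambda_0,r_0)=0$. Also $\mathcal L_0V=0$. Therefore $\mathcal L_0\psi(\lambda_0,r_0)=\kappa(N-1)/r_0>0$, a contradiction.
\end{proof}

From now on we fix $\beta\in(0,\theta)$ and put $\Phi:=F-\beta F^\circ$. Suppose that $A\subset B_d(o)$. For $r>d$ we have $u=\mm(A)$ on $B_{r-d}(o)$. Hence $F\ge\lambda\theta V(r-d)$ for $\lambda\le\mm(A)$, whereas $F^\circ\le\lambda V(r+a)$. So there is $r_\infty$ such that
\begin{equation}\label{infty}
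\Phi(\lambda,r)\ge0\qquad\text{for }0\le\lambda\le\mm(A),\ r\ge r_\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:B}]
Choose $a$ with $V(a)=\mm(A)$. We claim that $\Phi\ge0$. This is clear for $\lambda=0$. For $\lambda\ge\min\{V(a),V(r)\}$, it follows from
\[
F=\int_A\mm(B_r(x))\,d\mm(x)\ge\theta V(a)V(r)=\theta F^\circ .
\]
Moreover $-\Phi/r\le V(a)V(r)/r\to0$ as $r\downarrow0$. If $\Phi$ were negative somewhere, then by \eqref{infty} the function $-\Phi/r$ would attain a maximum $\kappa>0$ in $\Omega$. There $\Phi+\kappa r$ would have a minimum, contrary to Lemma \ref{lem:min}.

Letting $\beta\uparrow\theta$ gives $F\ge\theta F^\circ$. Let $b$ be the radius of $B^*$ and let $\lambda:=U(b,r)$. Then
\[
\int_{X\setminus B}u\,d\mm\ge F(\lambda,r)-\lambda\mm(B)\ge\theta\big(F^\circ(\lambda,r)-\lambda V(b)\big)=\theta\int_{|y|>b}U(|y|,r)\,dy .
\]
This is \eqref{GB} for $\rho=\one_{(0,r)}$.
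\end{proof}

\subsubsection*{Pencils of spheres}

Isoperimetry has not been used so far. It enters along the curves
\[
R_q(\tau):=\sqrt{\tau^2-2q\tau+a^2},\qquad q\in\R .
\]
When $|q|<a$, the spheres of centre $\tau e_1$ and radius $R_q(\tau)$ all meet $\partial B_a(0)$ in the hyperplane $\{x_1=q\}$. Wherever $\tau$ and $R_q$ are positive, $R_q'=h(\tau,R_q)$. So by \eqref{cap}, the function $\Lambda_q(\tau):=U(\tau,R_q(\tau))$ satisfies
\begin{equation}\label{Lambda}
\Lambda_q'=-R_q^{N-1}W(R_q')\le0 .
\end{equation}

\begin{lemma}\label{lem:pencil}
Let $0<\tau_1<\tau_2$, let $R_q$ be defined and positive on $[\tau_1,\tau_2]$, and let $\lambda\ge0$. If $\mm\{u(\cdot,R_q(\tau_1))\ge\lambda\}\ge\beta V(\tau_1)$, then
\[
\mm\big\{u(\cdot,R_q(\tau_2))\ge\lambda+\Lambda_q(\tau_2)-\Lambda_q(\tau_1)\big\}>\beta V(\tau_2).
\]
\end{lemma}

\begin{proof}
For $\lambda=0$ the set in question is $X$, which has infinite measure. Let $\lambda>0$, so that $E:=\{u(\cdot,R_q(\tau_1))\ge\lambda\}$ is compact. If $y:[\tau_1,\tau_2]\to X$ is $1$-Lipschitz, Lemma \ref{lem:grad} with $h=R_q'(\tau)$ gives, for a.e.\ $\tau$,
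\[
\frac d{d\tau}u_\eps(y(\tau),R_q(\tau))\ge R_q'\,\partial_ru_\eps-\lip u_\eps\ge-(R_q+\eps)^{N-1}W(R_q').
\]
Integrate, let $\eps\downarrow0$ and use \eqref{Lambda}. Since $X$ is geodesic, the set in the conclusion contains $E^{\tau_2-\tau_1}$. The claim follows from F) and $\beta<\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
Now choose $a$ with $\beta V(a)=\mm(A)$. Set
\[
Z:=\int_X(u-\lambda)_+\,d\mm,\qquad Z^\circ:=\int_{\R^N}(U-\lambda)_+\,dy,\qquad z:=Z-\beta Z^\circ .
\]
It suffices to prove that $z\le0$. Indeed, if $\beta V(b)=\mm(B)$ and $\lambda=U(b,r)$, this gives
\[
\int_Bu\,d\mm\le Z+\lambda\mm(B)\le\beta\big(Z^\circ+\lambda V(b)\big)=\beta\int_{|y|<b}U\,dy,
\]
and we let $\beta\uparrow\theta$. Observe that
\begin{equation}\label{loss}
z=-\Phi-\ell(r)V(r),\qquad\ell(r):=\int_A\Big(1-\frac{\mm(B_r(x))}{V(r)}\Big)d\mm(x).
\end{equation}
By A), $\ell$ is non-negative and non-decreasing.

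\medskip\noindent{\sl Step 1: a contact point.}
The function $\delta(r):=\max_{\lambda\ge0}z(\lambda,r)/V(r)$ is continuous and non-negative, because $z=0$ for $\lambda\ge\min\{V(a),V(r)\}$. For $r<a$ and $\lambda\le V(r)$ we have
\[
Z\le\Big(1-\frac\lambda{V(r)}\Big)\int_Xu\,d\mm\le(V(r)-\lambda)\mm(A),\qquad Z^\circ\ge(V(r)-\lambda)V(a-r).
\]
Hence $\delta(r)\le V(a)-V(a-r)\to0$ as $r\downarrow0$. We set $\delta(0):=0$.

Suppose that $\delta(\bar r)>0$ for some $\bar r$. Take $0<\kappa_0<\delta(\bar r)/\bar r$, and let $r_0$ maximize $\delta(r)-\kappa_0r$ on $[0,\bar r]$. Then $r_0>0$, $\delta(r_0)>0$ and
\begin{equation}\label{first}
\delta(r)\le\delta(r_0)-\kappa_0(r_0-r)\qquad(0<r\le r_0).
\end{equation}
Let $\lambda_0$ maximize $z(\cdot,r_0)$. Since $z(0,r_0)\le0$ and $Z(\lambda_0,r_0)>0$, we have $0<\lambda_0<\min\{\mm(A),V(r_0)\}$. In particular $(\lambda_0,r_0)\in\Omega$. Put $b:=\tau(\lambda_0,r_0)$. Maximality in $\lambda$, together with \eqref{Fder} and Lemma \ref{lem:model}, gives
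\begin{equation}\label{contact}
\mm\{u(\cdot,r_0)>\lambda_0\}=\mm\{u(\cdot,r_0)\ge\lambda_0\}=\beta V(b).
\end{equation}
We derive a contradiction in two cases, according to the sign of $h(b,r_0)$.

\medskip\noindent{\sl Step 2: the case $b^2+r_0^2<a^2$.}
Here we follow the pencils to smaller radii. Define
\[
u^\sharp(\tau,r):=\max\big\{\lambda\ge0:\mm\{u(\cdot,r)\ge\lambda\}\ge\beta V(\tau)\big\},\qquad e:=u^\sharp-U .
\]
By Lemma \ref{lem:pencil}, $\tau\mapsto e(\tau,R_q(\tau))$ is non-decreasing on intervals where $R_q>0$. The function $u^\sharp(\cdot,r)$ is the decreasing rearrangement of $u(\cdot,r)$ with respect to $\beta\,dV$. Consequently
\begin{equation}\label{leg}
\beta\int_0^\tau e(t,r)\,dV(t)\le z(U(\tau,r),r)\le\delta(r)V(r).
\end{equation}
By \eqref{contact}, both inequalities are equalities at $(\tau,r)=(b,r_0)$.

Let $k_0:=a^2-r_0^2>b^2$ and $q_0:=(b^2+k_0)/(2b)>\sqrt{k_0}$. Choose $r_1\in(0,r_0)$ so close to $r_0$ that $k_1:=a^2-r_1^2<q_0^2$. For $q\ge q_0$ and $i=0,1$, put
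\[
t_i(q):=q-\sqrt{q^2-k_i}.
\]
Then $t_0<t_1$, and $R_q$ decreases from $r_0$ to $r_1$ on $[t_0,t_1]$. Hence
\[
e(t_0(q),r_0)\le e(t_1(q),r_1).
\]
As $q$ decreases from $\infty$ to $q_0$, $t_0$ increases from $0$ to $b$, and $t_1$ increases from $0$ to some $b_1$. From $t_i'=-t_i/\sqrt{q^2-k_i}$ we get
\[
J:=\frac{dV(t_0)}{dV(t_1)}=\Big(\frac{t_0}{t_1}\Big)^N\sqrt{\frac{q^2-k_1}{q^2-k_0}} .
\]
Both factors lie in $(0,1)$ and increase with $q$. So $J$ is a decreasing function of $t_1$ with values in $(0,1)$, and each set $\{J>s\}$ is empty or an interval starting at $0$. Writing $J=\int_0^1\one_{\{J>s\}}\,ds$ and using \eqref{leg}, we obtain
\[
\delta(r_0)V(r_0)=\beta\int_0^be(t,r_0)\,dV(t)\le\beta\int_0^{b_1}e(t,r_1)J(t)\,dV(t)\le\delta(r_1)V(r_1).
\]
This contradicts \eqref{first}.

\medskip\noindent{\sl Step 3: the case $b^2+r_0^2\ge a^2$.}
Here we follow one pencil to larger radii. Let $q:=(b^2+a^2-r_0^2)/(2b)$, and write $R=R_q$ and $\Lambda=\Lambda_q$. We have $q\le b$, and $|q|<a$ because $|a-r_0|<b<a+r_0$. Thus on $[b,\infty)$ the function $R$ increases strictly from $r_0$ to $\infty$, and $|R'|<1$. The function $\Lambda$ decreases strictly from $\lambda_0$, and $(\Lambda,R)\in\Omega$. Put
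\[
\mathcal D:=\{(\lambda,R(\tau)):\ \tau\ge b,\ 0\le\lambda\le\Lambda(\tau)\},\qquad\Psi:=\Phi+\big(\delta(r_0)+\ell(r_0)\big)V(r).
\]
By \eqref{loss}, \eqref{first} and the monotonicity of $\ell$,
\begin{equation}\label{dir}
\Psi(\lambda_0,r_0)=0,\qquad\Psi(\lambda,r)\ge\kappa_0(r_0-r)V(r)\quad(\lambda\ge0,\ r\le r_0).
\end{equation}
By \eqref{contact} and Lemma \ref{lem:pencil}, on the upper boundary of $\mathcal D$ we have the Neumann condition
\begin{equation}\label{neu}
\partial_\lambda^-\Psi(\Lambda(\tau),R(\tau))=\mm\{u(\cdot,R(\tau))\ge\Lambda(\tau)\}-\beta V(\tau)>0\qquad(\tau>b).
\end{equation}

We claim that $\Psi\ge0$ on $\mathcal D$. If not, then by \eqref{infty} and $\lambda_0<\mm(A)$, the function $-\Psi/r$ attains a maximum $\kappa>0$ over $\mathcal D$. At that point $\Psi<0$, and $\Psi+\kappa r$ is minimal over $\mathcal D$. The point is not on $\{\lambda=0\}$, where $\Psi>0$. It is not on $\{r=r_0\}$ by \eqref{dir}, nor on the upper boundary by \eqref{neu}. So it is interior to $\mathcal D$ and lies in $\Omega$. This is excluded by Lemma \ref{lem:min}(ii), and the claim follows.

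It remains to show that $\Psi$ is negative on the upper boundary near the corner $(\lambda_0,r_0)$. Use $v=V(r)$ as the second variable. By Lemma \ref{lem:min}(i), $\partial_v^-F$ is the infimum of the backward difference quotients, so it is upper semicontinuous in $(\lambda,v)$. Since $\Psi-F$ is smooth near the corner, $\partial_v^-\Psi$ is upper semicontinuous there too. By \eqref{dir} it is negative at the corner. Hence $\partial_v^-\Psi\le-\kappa_1<0$ in a neighbourhood of the corner.

Let $\tau>b$ be close to $b$, and let $\tau'>\tau$ be sufficiently close to $\tau$. Using first this derivative bound and then \eqref{neu}, we get
\begin{align*}
\Psi(\Lambda(\tau'),R(\tau'))+\kappa_1V(R(\tau'))&\le\Psi(\Lambda(\tau'),R(\tau))+\kappa_1V(R(\tau))\\
&\le\Psi(\Lambda(\tau),R(\tau))+\kappa_1V(R(\tau)).
\end{align*}
So the continuous function $\Psi(\Lambda,R)+\kappa_1V(R)$ is non-increasing on an interval $[b,b']$ with $b'>b$. As $R$ is strictly increasing and $\Psi(\lambda_0,r_0)=0$, it follows that $\Psi(\Lambda(b'),R(b'))<0$. This contradicts the claim.

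Both cases are impossible. Hence $\delta\equiv0$, that is, $z\le0$.
\end{proof}

\subsection{Applications and Examples}

Assumption \ref{ass} is in force throughout.

\subsubsection*{Sharpness and rigidity}

\begin{proposition}\label{pr:sharp}
\begin{itemize}
\item[(i)] Let $X$ be a smooth manifold without boundary. If \eqref{GR} holds for all $\rho,f,g$ with a constant $\beta>0$ in place of $\theta$, also in the definition of the rearrangements, then $\beta\le\theta$.
\item[(ii)] The same is true for \eqref{GB}, on every space $X$.
\item[(iii)] If $\rho>0$ everywhere, and \eqref{GR} is an equality with both sides finite and non-zero, then $X$ is isometric to $\R^N$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) For a smooth bounded open set $E$, as $r\downarrow0$,
\[
\int_E\int_E\one_{\{\dd<r\}}\,d\mm\,d\mm=\mm(E)V(r)-\frac{\omega_{N-1}}{N+1}{\rm Per}(E)\,r^{N+1}+o(r^{N+1}).
\]
The same expansion holds in $\R^N$. The leading terms in \eqref{GR} cancel, and the next ones give ${\rm Per}(E)\ge N(\beta\omega_N)^{1/N}\mm(E)^{1-1/N}$. The sharpness in F) forces $\beta\le\theta$.

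(ii) Take $B=\emptyset$ and $\rho=\one_{(0,r)}$, divide by $V(r)$, and let $r\to\infty$.

(iii) The measure $\nu$ has unbounded support. By the layer-cake formula, there are level sets $A$ of $f$ and $B$ of $g$, of positive finite measure, for which equality holds with $\rho=\one_{(0,r)}$ for $\nu$-a.e.\ $r$. Letting $r\to\infty$ gives $\mm(A)\mm(B)=\theta^{-1}\mm(A)\mm(B)$. So $\theta=1$, and volume rigidity \cite{DPG} shows that $X=\R^N$.
\end{proof}

\subsubsection*{Mollifiers of radial type}

Define $\E_\rho$ on $X$ by using $\dd$ and $\mm$. The defect in Bishop's inequality, as seen by the kernel, is
\[
D_\rho(x):=\int_0^\infty\big(V(r)-\mm(B_r(x))\big)\,d\nu(r)\in[0,\infty].
\]
For integrable kernels it equals $\int_{\R^N}\rho(|y|)\,dy-\int_X\rho(\dd_x)\,d\mm$. On a smooth manifold it is finite for $\rho(t)=t^{-N-sp}$ when $0<sp<2$.

\begin{theorem}[Non-local P\'olya--Szeg\H{o} inequalities]\label{th:PS}
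For $1\le p<\infty$ and $v\in L^p(X)$,
\begin{align}
\E_\rho(v)+2\int_XD_\rho|v|^p\,d\mm&\ge\theta\,\E_\rho(v^*),\label{PS1}\\
\E_\rho(v)&\ge2\theta\iint\big(v^\circ(x)-v^*(y)\big)_+^p\,\rho(|x-y|)\,dx\,dy .\label{PS2}
\end{align}
\end{theorem}

\begin{proof}
We may assume that $v\ge0$. All terms are non-negative and linear in $\nu$, so we may also assume that $\rho=\one_{(0,r)}$.

For $p>1$, let $\pi$ be the measure with density $p(p-1)(s'-t')^{p-2}$ on $\{0<t'<s'\}$. For $p=1$, let $\pi$ be the image of Lebesgue measure on $(0,\infty)$ under $s'\mapsto(s',s')$. For $s,t\ge0$,
\[
(s-t)_+^p=\int\one_{\{s>s'\}}\one_{\{t\le t'\}}\,d\pi=s^p-\int\one_{\{s>s'\}}\one_{\{t>t'\}}\,d\pi .
\]
The first identity and Theorem \ref{th:B}, with $A=\{v>s'\}$ and $B=\{v>t'\}$, give \eqref{PS2}. The second identity gives
\[
\frac12\E_\rho(v)+\int_XD_\rho v^p\,d\mm=V(r)\|v\|_{L^p}^p-\int\Big(\int_{\{v>s'\}}\int_{\{v>t'\}}\one_{\{\dd<r\}}\,d\mm\,d\mm\Big)d\pi .
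\]
The same formula holds for $v^*$ in $\R^N$, with zero defect. Since $\|v\|_{L^p}^p=\theta\|v^*\|_{L^p}^p$, Theorem \ref{th:A} yields \eqref{PS1}.
\end{proof}

\begin{example}[Faber--Krahn inequality]
Let $\rho(|\cdot|)$ be integrable on $\R^N$, and let $E\subset X$ have finite measure. The norm on $L^2(E)$ of the operator with kernel $\rho(\dd(x,y))$ is at most the norm on $L^2(E^*)$ of the operator with kernel $\rho(|x-y|)$. This follows from \eqref{GR} and $\|f\|_{L^2}^2=\theta\|f^*\|_{L^2}^2$.
\end{example}

\subsubsection*{Asymptotic formulas}

We finally return to the kernel $\rho_s(t)=t^{-N-sp}$.

\begin{remark}
Let $X$ be a smooth manifold and let $v$ be Lipschitz with compact support. As $s\downarrow0$, we have $sD_{\rho_s}\to N\omega_N(1-\theta)/p$ locally uniformly. By \eqref{MS}, both sides of \eqref{PS1}, multiplied by $s$, tend to $\frac{2N\omega_N}p\|v\|_{L^p}^p$. So \eqref{PS1} becomes an equality in the Maz'ya--Shaposhnikova limit, for every such $v$ on every such manifold. In particular, the coefficient $2$ of the defect term cannot be lowered when $\theta<1$.
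\end{remark}

Inequality \eqref{PS2} has no defect term. It has the following consequence.

\begin{example}[Fractional isoperimetric inequality]
For $0<s<1$ and every Borel set $E$ of finite measure,
\[
\int_E\int_{X\setminus E}\frac{d\mm(y)\,d\mm(x)}{\dd(x,y)^{N+s}}\ge C(N,s,\theta)\,\mm(E)^{1-s/N},
\]
where
\[
C(N,s,\theta):=\theta\,\omega_N^{s/N-1}\int_{|x|<1}\int_{|y|>\theta^{-1/N}}\frac{dy\,dx}{|x-y|^{N+s}} .
\]
As $\theta\uparrow1$, this constant converges to the sharp Euclidean one. Moreover, the best constant $C_X(s)$ of the space $X$ satisfies
\[
\lim_{s\downarrow0}sC_X(s)=\lim_{s\downarrow0}sC(N,s,\theta)=N\omega_N\theta .
\]
\end{example}

\begin{proof}
The inequality is \eqref{GB} with $A=B=E$, after scaling. The limit $\theta\uparrow1$ follows from monotone convergence. The limit of $sC(N,s,\theta)$ follows from $s\int_{|y|>L}|y|^{-N-s}\,dy\to N\omega_N$ for each $L>0$.

For the upper bound on $C_X(s)$, test with a metric ball. By the annulus estimate in A), its indicator has finite energy for $p=1$ and $s<1$. So \eqref{MS} applies and gives $\limsup_{s\downarrow0}sC_X(s)\le N\omega_N\theta$.
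\end{proof}

\begin{remark}
For $\theta<1$ and fixed $s$, we do not claim that $C(N,s,\theta)$ is optimal. We do not know whether $A^\circ$ can be replaced by $A^*$ in \eqref{GB} at the cost of a second factor $\theta$. The analogue of \eqref{GR} for closed manifolds with positive Ricci curvature is also left open, because on the sphere the pencil of Step 3 may turn back to smaller radii.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AL} F. J. Almgren, E. H. Lieb, Symmetric decreasing rearrangement is sometimes continuous, \emph{J. Amer. Math. Soc.} 2 (1989).
\bibitem{AGS1} L. Ambrosio, N. Gigli, G. Savar\'e, Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below, \emph{Invent. Math.} 195 (2014).
\bibitem{AGS2} L. Ambrosio, N. Gigli, G. Savar\'e, Metric measure spaces with Riemannian Ricci curvature bounded from below, \emph{Duke Math. J.} 163 (2014).
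\bibitem{BT} A. Baernstein II, B. A. Taylor, Spherical rearrangements, subharmonic functions, and $*$-functions in $n$-space, \emph{Duke Math. J.} 43 (1976).
\bibitem{BK} Z. M. Balogh, A. Krist\'aly, Sharp isoperimetric and Sobolev inequalities in spaces with nonnegative Ricci curvature, \emph{Math. Ann.} 385 (2023).
\bibitem{BG} P. B\'erard, S. Gallot, In\'egalit\'es isop\'erim\'etriques pour l'\'equation de la chaleur et application \`a l'estimation de quelques invariants, \emph{S\'eminaire Goulaouic--Meyer--Schwartz} (1983--84).
\bibitem{BBM} J. Bourgain, H. Brezis, P. Mironescu, Another look at Sobolev spaces, in \emph{Optimal Control and Partial Differential Equations}, IOS Press, 2001.
\bibitem{Br} S. Brendle, Sobolev inequalities in manifolds with nonnegative curvature, \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{BS} A. Burchard, M. Schmuckenschl\"ager, Comparison theorems for exit times, \emph{Geom. Funct. Anal.} 11 (2001).
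\bibitem{CY} J. Cheeger, S.-T. Yau, A lower bound for the heat kernel, \emph{Comm. Pure Appl. Math.} 34 (1981).
\bibitem{DFP} E. Davoli, A. Fanizza, M. Picerni, Closing the gap: Maz'ya--Shaposhnikova and asymptotics of fractional perimeters, arXiv:2605.03955.
\bibitem{DPG} G. De Philippis, N. Gigli, Non-collapsed spaces with Ricci curvature bounded from below, \emph{J. \'Ec. polytech. Math.} 5 (2018).
\bibitem{FS} R. L. Frank, R. Seiringer, Non-linear ground state representations and sharp Hardy inequalities, \emph{J. Funct. Anal.} 255 (2008).
\bibitem{GYZ} J. Gao, Z. Yu, J. Zhang, A geometric characterization of the Maz'ya--Shaposhnikova limit on metric measure spaces, arXiv:2609.26666.
\bibitem{Gi} N. Gigli, On the differential structure of metric measure spaces and applications, \emph{Mem. Amer. Math. Soc.} 236 (2015).
\bibitem{GRS} N. Gigli, T. Rajala, K.-T. Sturm, Optimal maps and exponentiation on finite-dimensional spaces with Ricci curvature bounded from below, \emph{J. Geom. Anal.} 26 (2016).
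\bibitem{HPXZ} B.-X. Han, A. Pinamonti, Z. Xu, K. Zambanini, Maz'ya--Shaposhnikova meet Bishop--Gromov, \emph{Potential Anal.}; arXiv preprint, 2024.
\bibitem{Kn} M. Kneser, \"Uber den Rand von Parallelk\"orpern, \emph{Math. Nachr.} 5 (1951).
\bibitem{LL} E. H. Lieb, M. Loss, \emph{Analysis}, 2nd ed., Amer. Math. Soc., 2001.
\bibitem{MS} V. Maz'ya, T. Shaposhnikova, On the Bourgain, Brezis, and Mironescu theorem concerning limiting embeddings of fractional Sobolev spaces, \emph{J. Funct. Anal.} 195 (2002).
\bibitem{Pin} A. Pinamonti, Decoupling and tail laws for small-order metric-valued nonlocal energies: a structural view of the Maz'ya--Shaposhnikova formula, arXiv:2610.01958.
\bibitem{Riesz} F. Riesz, Sur une in\'egalit\'e int\'egrale, \emph{J. London Math. Soc.} 5 (1930).
\bibitem{St} K.-T. Sturm, On the geometry of metric measure spaces II, \emph{Acta Math.} 196 (2006).
\bibitem{Ta} G. Talenti, Elliptic equations and rearrangements, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 3 (1976).
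\end{thebibliography}

\end{document}
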